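\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[subsection]{Definition}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\mm}{/\!/}
\newcommand{\tmf}{\mathit{tmf}}
\newcommand{\Tmf}{\mathit{Tmf}}
\newcommand{\mmf}{\mathit{mmf}}
\newcommand{\str}{\mathit{string}}
\newcommand{\gl}{\mathit{gl}_1}
\newcommand{\mot}{\mathrm{mot}}
\DeclareMathOperator{\Sq}{Sq}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\ord}{ord}

\begin{document}

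\title{Commutative ring spectra with cohomology $A\mm A(2)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the $2$-complete connective $E_\infty$ ring spectra whose mod $2$
cohomology is $A\mm A(2)$, both classically and in $\C$-motivic homotopy theory.
There are uncountably many, indexed by $(\Z_2^\times/\pm1)\times\Z_2$.
The method is a study of the subrings of $2$-adic Laurent series in the
$j$-invariant that are closed under the Frobenius lift.

Among the classical examples, $\tmf$ is the only one that has an $E_\infty$
string orientation.
\end{abstract}

\maketitle

\section{Introduction}

In this article we find all of the commutative ring spectra that realize the
module $A\mm A(2)$. Here $A$ is the mod $2$ Steenrod algebra, and $A(2)$ is the
subalgebra generated by $\Sq^1$, $\Sq^2$, and $\Sq^4$.

Isaksen \cite{I} computed the cohomology of motivic $A(2)$ and speculated about
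a ``motivic modular forms'' spectrum $\mmf$. He considered two properties that
it should have. Its Adams spectral sequence should begin with the cohomology of
$A(2)$, and its Adams-Novikov spectral sequence should come from elliptic
curves. Gheorghe, Isaksen, Krause, and Ricka \cite{GIKR} later built $\mmf$ over
$\C$ out of $\tmf$. The module $A\mm A(2)$ makes no reference to elliptic
curves, so one may ask whether it forces them to appear. In other words, are
$\tmf$ and $\mmf$ determined, as commutative rings, by their cohomology?

There are several related uniqueness theorems. The $2$-complete spectra $ko$ and
$BP\langle n\rangle$ are determined by their cohomology \cite{AP} \cite{AL}.
Lawson and Naumann \cite{LN} showed that an $E_\infty$ form of
$BP\langle 2\rangle$ is determined by its formal group, and Davies \cite{D}
proved a uniqueness theorem for the sheaf of elliptic cohomology theories.
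The two multiplicative results take the formal group as given. We start from
the cohomology alone.

\begin{defn}
A \emph{realization} is a $2$-complete, bounded below $E_\infty$ ring spectrum
$R$ such that $H^*(R;\F_2)$ is isomorphic to $A\mm A(2)$ as an $A$-module.
\end{defn}

\begin{thm}\label{thm:main}
There is a realization $R_{\lambda,c}$ for each $\lambda$ in
$\Z_2^\times/\pm1$ and each $c$ in $\Z_2$, with the following properties.
\begin{enumerate}
\item Every realization is equivalent, as an $E_\infty$ ring, to some
$R_{\lambda,c}$.
\item No two of the $R_{\lambda,c}$ are equivalent, even as homotopy ring
spectra.
\item $R_{1,0}$ is the $2$-completion of $\tmf$.
\end{enumerate}
\end{thm}

The parameter $\lambda$ is an unramified twist by an Adams operation, as for
forms of $K$-theory \cite{Mo}. It is the only freedom in the
$K(2)$-localization, so the cohomology does force the supersingular elliptic
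curve to appear. The parameter $c$ records how the supersingular disc is
completed to a projective line. The ring $\pi_0L_{K(1)}R_{\lambda,c}$ is a
completed polynomial ring on a class $y$, and the Frobenius lift takes $y$ to
$y^2-2c$ modulo $4$. This map has one critical point. The critical point is
fixed precisely when $c=0$, and then it is the cusp of the modular curve.

One further condition singles out $\tmf$. Ando, Hopkins, and Rezk \cite{AHR}
constructed an $E_\infty$ map $\mathit{MString}\to\tmf$. We prove a converse.

\begin{thm}\label{thm:string}
If a realization $R$ admits an $E_\infty$ map $\mathit{MString}\to R$, then $R$
is equivalent to the $2$-completion of $\tmf$ as an $E_\infty$ ring.
\end{thm}

Finally, Theorem \ref{thm:motivic} shows that the $\C$-motivic classification is
the same as the classical one. Thus there are uncountably many motivic
$E_\infty$ rings whose Adams $E_2$-term is the ring computed in \cite{I}.

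Our results concern ring spectra. We do not study the underlying spectra of the
$R_{\lambda,c}$, and we do not consider base fields other than $\C$.

\subsection{Organization of the paper}
Section \ref{sctn:background} collects the known facts that we use. In Section
\ref{sctn:subrings}, we solve the algebraic problem that produces $c$. Section
\ref{sctn:K2} studies the $K(2)$-localization and produces $\lambda$. We
construct $R_{\lambda,c}$ in Section \ref{sctn:construct} and prove Theorem
\ref{thm:main} in Section \ref{sctn:classify}. Section \ref{sctn:string} treats
string orientations, and Section \ref{sctn:mmf} treats motivic spectra.

\subsection{Acknowledgments}
The gluing method comes from the construction of $\tmf$ by Goerss, Hopkins, and
Miller \cite{Be}. Lawson and Naumann \cite{LN} recognized that the essential
condition in such a gluing is the closure of a subring under the operation
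$\theta$. Section \ref{sctn:construct} depends on the presentation of
$L_{K(1)}\tmf$ due to Hopkins \cite{Ho} and Laures \cite{La}. The gap in Lemma
\ref{lem:gap} is of the kind studied by Mahowald and Rezk \cite{MR}. Section
\ref{sctn:string} uses the logarithm in the manner of \cite{AHR}. Proposition
\ref{prop:subrings} is a $2$-adic analogue of the description of quadratic-like
maps with a given external class \cite{DH}.

\section{Background}\label{sctn:background}

This section fixes notation and states the results that we take as input.
Homology has coefficients in $\F_2$, and $\tmf$ and $KO$ are $2$-completed.
Tensor products with $KO_*$ are also completed. We write $\Z_2\langle y\rangle$
for the $2$-adic completion of $\Z_2[y]$. For a spectrum $X$, we write
\[
X^+=L_{K(1)}X\times_{L_{K(1)}L_{K(2)}X}L_{K(2)}X .
\]

A realization $R$ is connective, its homotopy groups are finitely generated over
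$\Z_2$, and $\pi_0R=\Z_2$. The map $R\to H\F_2$ identifies $H_*R$ with
$A_*\square_{A(2)_*}\F_2$. Since $A\mm A(2)$ is cyclic, every ring map between
realizations is an equivalence.

\subsection{Lubin-Tate theory}
Let $k=\overline{\F}_2$, let $W$ be its ring of Witt vectors, and let $\sigma$
be the Frobenius of $W$. Let $S_W$ be the spherical Witt vectors. Let $E$ be the
Lubin-Tate spectrum of the supersingular curve $y^2+y=x^3$ over $k$, so
$E_*=W[[u_1]][u^{\pm1}]$. The group
$\bS\rtimes\mathrm{Gal}(k/\F_2)$ acts on $E$ by $E_\infty$ maps \cite{GH}, where
$\bS$ is the automorphism group of the formal group. Write $\varphi$ for the
Frobenius element. A central element $\lambda$ of $\Z_2^\times\subseteq\bS$ acts
on $E_{2n}$ as multiplication by $\lambda^n$.

Let $F\subseteq\bS$ be the automorphism group of the curve. It has order $24$
and is normalized by $\varphi$. Every subgroup of $\bS$ of order $24$ is
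conjugate to $F$, and the normalizer of $F$ in $\bS$ is $\Z_2^\times F$
\cite{He}.

\subsection{Topological modular forms}\label{subsctn:tmf}
The spectrum $\tmf$ is a realization \cite{Ma}. The spectrum $\tmf^+$ is the
$2$-completion of $\Tmf$. Its homotopy groups are finitely generated over
$\Z_2$, and $\pi_n\tmf\to\pi_n\tmf^+$ is an isomorphism for $n\geq-20$
\cite{Ko}.

Let $B$ and $B_W$ be the $2$-adic completions of $\Z_2((j))$ and $W((j))$, and
put $t=j^{-1}$. We need the following facts from \cite{Be} and \cite{Ho}.
There is a map $\tmf\to E$ that is fixed by $F$ and $\varphi$. It identifies
$L_{K(2)}(\tmf\wedge S_W)$ with $L_W=E^{hF}$. We have $\pi_0L_W=W[[j]]$, where
$\varphi$ acts on the coefficients. For $L'_W=L_{K(1)}L_W$, we have
\[
\pi_*L_{K(1)}(\tmf\wedge S_W)=KO_*\otimes W\langle t\rangle,\qquad
\pi_*L'_W=KO_*\otimes B_W .
\]
The modular form $c_4$ generates $\pi_8$ in both cases, and $c_4\equiv v_1^4$ in
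$E_*/2$. The map $B_W\to\pi_0L_{K(1)}E$ is injective, also modulo $2$.

\subsection{$K(1)$-local $E_\infty$ rings}\label{subsctn:K1}
For a $K(1)$-local $E_\infty$ ring $M$, the ring $\pi_0M$ has a natural
operation $\theta$ such that
\[
\theta(a+b)=\theta a+\theta b-ab,\qquad
\theta(ab)=a^2\theta b+b^2\theta a+2\,\theta a\,\theta b .
\]
Thus $\psi(a)=a^2+2\theta a$ is a ring map. On $B_W$, it is the continuous
$\sigma$-semilinear map that takes $j(q)$ to $j(q^2)$.

Let $\zeta$ be the generator of $\pi_{-1}L_{K(1)}S$, and let $T_\zeta$ be the
$K(1)$-local $E_\infty$ ring obtained by killing it. A map $T_\zeta\to M$ is a
nullhomotopy of $\zeta$ in $M$. The following facts are due to Hopkins
\cite{Ho}; see \cite[Sections 3 and 5]{CV} for complete proofs. The ring
$KO_0T_\zeta$ is the free complete $\theta$-ring on a class $b$ given by the
nullhomotopy. The class $f=\psi(b)-b$ lies in $\pi_0T_\zeta$, and
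\[
\pi_*T_\zeta=KO_*\otimes\Z_2[f,\theta f,\theta^2f,\ldots].
\]
There is a map $T_\zeta\to L_{K(1)}\tmf$ that takes $f$ to $t$ modulo $2$.

Changing a nullhomotopy by an element $x$ of $\pi_0M$ changes $b$ by $x$.
Therefore it changes the image of $f$ by $\psi(x)-x$. To see this, it suffices
to consider the free $T_\zeta$-algebra on $x$, where $\pi_0$ injects into $KO_0$.

For $h$ in $\Z_2\langle f\rangle$, let $T_\zeta(h)$ be the $K(1)$-local
$E_\infty$ ring obtained from $T_\zeta$ by killing $r=\theta f-h(f)$. By
induction, $\theta^nr-\theta^{n+1}f$ involves only $f,\ldots,\theta^nf$. Hence
$f,r,\theta r,\ldots$ are also polynomial generators of $\pi_0T_\zeta$. As a
module, $T_\zeta(h)$ is the quotient of $T_\zeta$ by $r,\theta r,\ldots$. Just
as in \cite{Ho}, we obtain
\begin{equation}\label{eq:Th}
\pi_*T_\zeta(h)=KO_*\otimes\Z_2\langle f\rangle .
\end{equation}

\subsection{Finite complexes}
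There is a finite complex $D$ with even cells, in dimensions $0$ through $12$,
whose cohomology is $A(2)\mm E(2)$ as an $A(2)$-module \cite{Ma}. Here $E(2)$ is
the exterior algebra on $Q_0$, $Q_1$, and $Q_2$. For a realization $R$, the
cohomology of $R\wedge D$ is $A\mm E(2)$. By \cite[Theorem A]{AL}, a bounded
below spectrum of finite type over $\Z_2$ with this cohomology is the
$2$-completion of $BP\langle2\rangle$. Therefore
\begin{equation}\label{eq:D}
R\wedge D\simeq\tmf\wedge D .
\end{equation}

Let $Y=S/2\wedge S/\eta$, with bottom cell $\iota$. It has a self-map
$v:\Sigma^2Y\to Y$ that is a $K(1)$-equivalence \cite{DM}. The cofiber $A_1$ of
$v$ has cells in dimensions $0$ through $6$. We write $V_nX$ for
$\pi_n(X\wedge Y)$.

\begin{lemma}\label{lem:V}
Let $M$ be a $K(1)$-local ring spectrum such that $\pi_0M$ is torsion-free,
$\pi_1M=\eta\cdot\pi_0M$, and $\pi_{-1}M=\pi_{-2}M=\pi_{-3}M=0$. Then
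$V_*M=(\pi_0M/2)[v^{\pm1}]\iota$.
\end{lemma}

\begin{proof}
The long exact sequences for $\eta$ and $2$ give $V_0M=\pi_0M/2$ and $V_1M=0$.
The map $v$ acts invertibly.
\end{proof}

\section{Subrings that are closed under Frobenius}\label{sctn:subrings}

In this section we find the subrings of $B$ that can occur as $\pi_0L_{K(1)}R$.
We begin with an estimate for $\psi$. The function
$x=\Delta(q^2)/\Delta(q)$ satisfies the classical identities
\[
j(q)=\frac{(1+256x)^3}{x},\qquad j(q^2)=\frac{(1+16x)^3}{x^2},\qquad
\frac{c_4(q^2)}{c_4(q)}=\frac{1+16x}{1+256x}.
\]
The first one shows that $x/t$ lies in $1+256t\,\Z[[256t]]$. Writing $w_0$ for
$c_4(q^2)/c_4(q)$, we find that
\begin{equation}\label{eq:psi}
\psi(t)\in t^2\big(1+16t\,\Z[[16t]]\big),\qquad w_0\equiv1+16t\pmod{32}.
\end{equation}

\begin{defn}
A \emph{complement} is a subring $\cO$ of $B$ such that
$B=\cO\oplus j\Z_2[[j]]$. It is \emph{stable} if $\theta(\cO)\subseteq\cO$.
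\end{defn}

For $\beta$ in $j\Z_2[[j]]$, put $y=t+\beta$. The subring $\Z_2\langle y\rangle$
is a complement, as one sees modulo $2$. Every complement has this form for a
unique $\beta$, because $y$ must be the $\cO$-component of $t$. It is stable if
and only if it contains $\theta y$. Let $\pi_\beta:B\to j\Z_2[[j]]$ be the
projection with kernel $\Z_2\langle y\rangle$.

\begin{prop}\label{prop:subrings}
For each $c$ in $\Z_2$, there is a unique series $\beta_c=cj+\cdots$ such that
$\cO_c=\Z_2\langle t+\beta_c\rangle$ is a stable complement. Moreover,
$\beta_0=0$.
\end{prop}

\begin{proof}
Let $\ord$ be the $2$-adic valuation, and define
\[
\nu\Big(\sum a_nj^n\Big)=\inf_n\,(n+\ord a_n).
\]
This is a complete valuation on the subring of $B$ where it is not $-\infty$.
From \eqref{eq:psi}, we have $\nu(\psi j)=2$ and $\nu(\theta t)\geq0$.

Let $y=t+\beta$ and $y'=t+\beta'$, and let $m=\nu(\beta-\beta')$. For any
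restricted power series $G$, factoring $y^n-(y')^n$ shows that
\begin{equation}\label{eq:lip}
\nu\big(G(y)-G(y')\big)\geq\nu(G(t))+m+1 .
\end{equation}
In particular, the bijection $G(t)+z\mapsto G(y)+z$, where $z$ lies in
$j\Z_2[[j]]$, is the identity plus a contraction. Hence it is an isometry, and
\begin{equation}\label{eq:isom}
\nu\big(G(y)+z\big)=\min\big(\nu(G(t)),\nu(z)\big).
\end{equation}

Now $\theta y=\theta t+\theta\beta-t\beta$. If $\beta=cj+\cdots$, then
$\pi_\beta(t\beta)=t\beta-c$. Therefore the series that we seek are exactly the
fixed points of the map
\[
\Phi_c(\beta)=cj+j\,\pi_\beta(\theta t+\theta\beta)
\]
from $j\Z_2[[j]]$ to itself. We will show that $\Phi_c$ is a contraction.

Put $\delta=\beta-\beta'$. Since $\delta$ has no constant term, both
$\nu(\psi\delta)$ and $\nu(\delta^2)$ are at least $m+1$. Thus
$\nu(\theta\delta)\geq m$, and
\begin{equation}\label{eq:theta}
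\nu(\theta\beta-\theta\beta')=\nu(\theta\delta-\beta'\delta)\geq m .
\end{equation}
It follows that $z'=\theta t+\theta\beta'$ has $\nu(z')\geq0$. Write
$z'=G(y')+\pi_{\beta'}z'$, so $\nu(G(t))\geq0$ by \eqref{eq:isom}. Then
\[
\Phi_c(\beta)-\Phi_c(\beta')
=j\,\pi_\beta\big(\theta\beta-\theta\beta'+G(y')-G(y)\big).
\]
By \eqref{eq:lip}, \eqref{eq:isom}, and \eqref{eq:theta}, this has valuation at
least $m+1$. So $\Phi_c$ has a unique fixed point. Finally, $\Phi_0(0)=0$
because $\theta t$ lies in $\Z_2\langle t\rangle$.
\end{proof}

Write $y_c=t+\beta_c$, and define a restricted power series $Q_c$ by
$\psi(y_c)=Q_c(y_c)$. We regard $Q_c$ as a self-map of the closed unit disc in
$\overline{\mathbb{Q}}_2$.

\begin{lemma}\label{lem:critical}
We have $Q_c(y)\equiv y^2-2c$ modulo $4$, and $Q_c'(y)/2\equiv y$ modulo $2$.
In particular, $Q_c$ has exactly one critical point, and it is simple. This
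point is fixed by $Q_c$ if and only if $c=0$, in which case it is the origin.
\end{lemma}

\begin{proof}
The case $c=0$ follows from \eqref{eq:psi}, so let $c\neq0$. We have
$\beta_c=cj+\Phi_0(\beta_c)$, where $\nu(\Phi_0(\beta_c))>\nu(\beta_c)$. Hence
$\nu(\beta_c)$ equals $m=1+\ord c$.

Write $\theta t=G_0(t)$, where $G_0(t)$ is divisible by $8t^3$. The element
$G_0(t)-G_0(y_c)+\theta\beta_c$ has valuation at least $m$, by \eqref{eq:lip}
and \eqref{eq:theta}. Let $G_1(y_c)$ be its $\cO_c$-component. By
\eqref{eq:isom}, the $n$th coefficient of $G_1$ is divisible by $2^{n+1}c$.
Taking $\cO_c$-components in the formula for $\theta y_c$ gives
\[
Q_c(y)=y^2-2c+2G_0(y)+2G_1(y).
\]
The congruences follow, and Weierstrass preparation gives a unique simple
critical point $z$. It satisfies $z+G_0'(z)=-G_1'(z)$, so it is divisible by
$4c$. But then $Q_c(z)\equiv-2c$ modulo $4c$, so $Q_c(z)\neq z$.
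\end{proof}

\begin{lemma}\label{lem:AS}
For a stable complement $\cO$, the map $\psi-1$ is bijective on $B/\cO$ and on
$B/(\cO+2B)$.
\end{lemma}

\begin{proof}
The group $B/\cO$ is complete and torsion-free. Modulo $2$, the map is the
bijection $x\mapsto x^2-x$ of $j\F_2[[j]]$.
\end{proof}

\section{The $K(2)$-localization}\label{sctn:K2}

In this section we determine the ring maps from a realization $R$ to $E$. We
then describe the spectra that can occur as $L_{K(2)}R$.

Let $X(4)$ be the Thom spectrum over $\Omega SU(4)$, so
$H_*X(4)=\F_2[b_1,b_2,b_3]$ with $b_i$ in degree $2i$. Let $P=R\wedge X(4)$,
which is a homotopy commutative ring spectrum.

\begin{lemma}\label{lem:P}
The spectrum $P$ is complex orientable, and
$\pi_*P=\Z_2[z_1,z_2,z_3,v_1,v_2]$. The images of $z_1$, $z_2$, and $z_3$ in
$H_*X(4)$ generate a subring over which $H_*X(4)$ is free of rank $8$.
\end{lemma}

\begin{proof}
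The Adams $E_2$-term for $P$ is $\Ext_{A(2)_*}(\F_2,H_*X(4))$. Let
$D_*=\F_2[\xi_1^2,\xi_2^2]/(\xi_1^8,\xi_2^4)$ be the Hopf algebra of squares in
$A(2)_*$. It has rank $8$, and the quotient is $E(2)_*$. The algebra $H_*X(4)$
is a $D_*$-comodule algebra that surjects onto $D_*$. By the Milnor-Moore
theorem \cite[Appendix A1.1]{Ra}, it is isomorphic to $D_*\otimes N$ as a
comodule and as a module over its ring $N$ of primitives. Since the polynomial
ring $H_*X(4)$ is finite and free over $N$, the ring $N$ is polynomial on three
generators.

The Cartan-Eilenberg spectral sequence now identifies the $E_2$-term with the
$D_*$-primitives in $\F_2[q_0,q_1,q_2]\otimes H_*X(4)$. Filter the first factor
by trivial comodules. This shows that the $E_2$-term is a free $N$-module, and
that its quotient by the augmentation ideal of $N$ is
$\Ext_{E(2)_*}(\F_2,\F_2)=\F_2[q_0,q_1,q_2]$. Therefore it is polynomial over
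$N$ on any lifts of $q_0$, $q_1$, and $q_2$.

Everything lies in even stems, so the spectral sequence collapses and $P$ is
complex orientable. A ring map $BP\to P$ is compatible with the maps of
$E_2$-terms to $\Ext_{E(2)_*}(\F_2,\F_2)$. Hence $2$, $v_1$, and $v_2$ are
detected by lifts of $q_0$, $q_1$, and $q_2$. Choose the $z_i$ to be detected
by generators of $N$.
\end{proof}

Let $\cX(R)$ be the set of homotopy classes of ring maps $R\to E$. Write $K_*X$
for $E_*X/(2,u_1)$.

\begin{prop}\label{prop:points}
Let $R$ be a realization.
\begin{enumerate}
\item $E_*R$ is even, the sequence $(2,u_1)$ is regular on it, and $K_0R$ is the
ring of locally constant $k$-valued functions on a profinite set. This set is
$\cX(R)$.
\item The space of $E_\infty$ maps $R\to E$ is discrete and equal to $\cX(R)$.
\item $\bS$ acts transitively on $\cX(R)$, with stabilizers of order $24$.
\end{enumerate}
\end{prop}

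\begin{proof}
We describe $E_*P$ in two ways. The Thom isomorphism gives
$E_*P=E_*R[b_1,b_2,b_3]$. Landweber exactness gives
\[
E_*P=E_*\otimes_{MU_*}MU_*MU\otimes_{MU_*}\pi_*P,
\]
which is flat over $\pi_*P$. So $E_*R$ is even, and $(2,u_1)$ is regular on it.

Forget the gradings. The second description shows that $\Spec K_*P$ is the
scheme of isomorphisms between the formal group of $E/(2,u_1)$ and the formal
group of $P$. By Lazard's theorem, it is a pro-\'etale $\bS$-torsor over the
height $2$ locus
\[
U=\Spec k[z_1,z_2,z_3,v_2^{\pm1}].
\]
Thus $K_*P=K_0R[u^{\pm1},b_1,b_2,b_3]$ is reduced, and its quotient domains have
transcendence degree at most $4$ over $k$. Consequently $K_0R$ is reduced and
algebraic over $k$, so it is the ring of functions on a profinite set
$\cX=\lim\cX_i$.

The homotopy of $L_{K(2)}(E\wedge R)$ is the completion of $E_*R$, and it is
pro-free \cite[Section 8]{HS}. Lifting idempotents identifies
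$L_{K(2)}(E\wedge R)$ with the $K(2)$-local colimit of the $E_\infty$
$E$-algebras $E^{\cX_i}$. Therefore the space of $E_\infty$ maps $R\to E$ is
$\cX$. By pro-freeness, a map of spectra $R\to E$ is determined up to homotopy
by the induced map $E_0R\to E_0$. For a ring map, this is evaluation at a point
of $\cX$. This proves (1) and (2).

Since $U$ is connected, $\bS$ acts transitively on the set $\cX$ of components
of $\Spec K_*P$. The component of a point $x$ is
$\Spec k[u^{\pm1},b_1,b_2,b_3]$, and it is a torsor over $U$ for the stabilizer
of $x$. It remains to find the degree of the corresponding map of rings.

This map takes $v_2$ to a unit multiple of $u^3$. Because $R$ is connective, a
class $z_i$ of degree $2n$ lifts to $R\wedge X(4)^{(2n)}$. Hence its image is
its image in $H_{2n}X(4)$, plus terms that involve positive powers of $u$. By
Lemma \ref{lem:P}, the quotient $k[u,b_1,b_2,b_3]/(v_2,z_1,z_2,z_3)$ has
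dimension $3\cdot8$. So $k[u,b_1,b_2,b_3]$ is free of rank $24$ over
$k[z_1,z_2,z_3,v_2]$, and the stabilizer has order $24$.
\end{proof}

\begin{defn}\label{defn:lambda}
Choose $x$ in $\cX(R)$ whose stabilizer in $\bS$ is $F$. By transitivity, $x$ is
fixed by $s\varphi$ for some $s$ in $\bS$. This $s$ normalizes $F$, so we may
take it to be an element $\lambda$ of $\Z_2^\times$. Let $\lambda(R)$ be its
class modulo $\pm1$. Let $\cO(R)$ be the image of the map
$\pi_0L_{K(1)}R\to\pi_0L_{K(1)}E$ induced by $x$.
\end{defn}

Any other choice of $x$ differs by a central element, which acts trivially on
$\pi_0L_{K(1)}E$. Therefore $\lambda(R)$ and $\cO(R)$ are invariants of the
homotopy ring spectrum $R$.

For $\lambda$ in $\Z_2^\times$, let $L_\lambda$ be the homotopy fixed points of
$E$ for the discrete group generated by $F$ and $\lambda\varphi$. Let
$L'_\lambda=L_{K(1)}L_\lambda$. These $E_\infty$ rings depend only on
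$\pm\lambda$. As spectra, they are the fibers of $\lambda\varphi-1$ on $L_W$ and
$L'_W$.

\begin{lemma}\label{lem:L}
\mbox{}
\begin{enumerate}
\item $\pi_0L'_\lambda=B$, and $L'_\lambda$ satisfies the hypotheses of Lemma
\ref{lem:V}. The image of $\pi_0L_\lambda$ in $B$ is $\Z_2[[j]]$.
\item For $-16\leq n\leq-1$, the map $V_nL_\lambda\to V_nL'_\lambda$ is
injective. When $n$ is even, its image is $j\F_2[[j]]v^{n/2}\iota$.
\item The map $L_\lambda\wedge S_W\wedge A_1\to L_W\wedge A_1$ is an
equivalence.
\end{enumerate}
\end{lemma}

\begin{proof}
The element $\lambda\varphi$ acts by $\sigma$ on the coefficients of $\pi_0L_W$
and of $\pi_0L'_W$. The groups $\pi_1L'_W$ and $\pi_2L'_W$ are generated by
$\eta$ and $\eta^2$, so the same holds for them. Part (1) follows because
$\sigma-1$ is surjective on $W$ and on $k$.

The gap in the homotopy of $\Tmf$ shows that $V_n(\tmf\wedge S_W)^+$ is zero for
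$-17\leq n\leq-1$, and that it is $k\iota$ for $n=0$. Consider the
Mayer-Vietoris sequence, and apply Lemma \ref{lem:V}. For $-16\leq n\leq0$, we
find that $V_nL_W$ injects into $V_nL'_W$, which is $k((j))v^{n/2}\iota$ for
even $n$ and zero for odd $n$. The image is a $k[[j]]$-submodule. For even
$n<0$, it is complementary to $k[t]v^{n/2}\iota$, so it is
$jk[[j]]v^{n/2}\iota$. Similarly, it is $k[[j]]\iota$ for $n=0$. Again
$\lambda\varphi$ acts on the coefficients, and part (2) follows.

The $W$-module $\pi_n(L_W\wedge A_1)=\pi_n(\tmf^+\wedge A_1)\otimes W$ has
finite length, and $\lambda\varphi$ is a $\sigma$-semilinear automorphism of it.
By Lang's theorem, $\lambda\varphi-1$ is surjective, and the module is extended
from its fixed points. This is part (3).
\end{proof}

\section{Construction of the realizations}\label{sctn:construct}

We now glue a $K(1)$-local ring to $L_\lambda$ along a stable complement. Fix
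$\lambda$ and $c$, and write $\cO=\cO_c$ and $y=y_c$.

\begin{lemma}\label{lem:f}
There is an $E_\infty$ map $T_\zeta\to L'_\lambda$ such that the image of $f$
lies in $\cO$ and is congruent to $y$ or $y+1$ modulo $2$.
\end{lemma}

\begin{proof}
A map exists because $\pi_{-1}L'_\lambda=0$. We can change $f$ by any element
$\psi(x)-x$, so Lemma \ref{lem:AS} allows us to assume that $f$ lies in $\cO$.
Its reduction $\bar f$ is a polynomial in $y$. Using $x=y^n$ repeatedly, we can
arrange that $\bar f$ is constant or has odd degree.

In $L'_W$, compare our nullhomotopy with the one that comes from
$L_{K(1)}\tmf$. This shows that $\bar f-t=x^2-x$ for some $x$ in $k((j))$. The
right side cannot have a pole of odd order, so $\bar f$ has degree $1$.
\end{proof}

For this map, $\cO=\Z_2\langle f\rangle$. Since $\cO$ is stable, $\theta f=h(f)$
for some restricted power series $h$. Put $M=T_\zeta(h)$, and choose an
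extension $M\to L'_\lambda$. By \eqref{eq:Th}, it identifies $\pi_0M$ with
$\cO$.

\begin{defn}
The $E_\infty$ ring $R_{\lambda,c}$ is the connective cover of
$T=M\times_{L'_\lambda}L_\lambda$.
\end{defn}

We fix these choices once and for all. Theorem \ref{thm:main} will show that
they do not matter.

\begin{lemma}\label{lem:gapT}
The group $\pi_nT$ is zero for $-13\leq n\leq-1$.
\end{lemma}

\begin{proof}
We have $\F_2((j))=\F_2[y]\oplus j\F_2[[j]]$. By Lemmas \ref{lem:V} and
\ref{lem:L}, the map $V_nM\oplus V_nL_\lambda\to V_nL'_\lambda$ is bijective for
$-16\leq n\leq-1$ and surjective for $n=0$. So $V_nT=0$ for $-16\leq n\leq-1$.
Since $T$ is $2$-complete, $\pi_n(T/\eta)$ vanishes in the same range. Hence
$\eta:\pi_{n-1}T\to\pi_nT$ is surjective in that range. Now use that $\eta^4=0$.
\end{proof}

\begin{prop}\label{prop:exist}
The ring $R=R_{\lambda,c}$ is a realization, with $L_{K(2)}R=L_\lambda$ and
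$L_{K(1)}R=M$. Its invariants are $\lambda(R)=\lambda$ and $\cO(R)=\cO_c$.
\end{prop}

\begin{proof}
The homotopy groups of $R$ are derived $2$-complete, so $R$ is $2$-complete.
Smashing with $A_1$ kills $K(1)$-local spectra, so
$T\wedge A_1=L_\lambda\wedge A_1$. The cells of $A_1$ lie in dimensions $0$
through $6$. Thus Lemma \ref{lem:gapT} shows that $R\wedge A_1$ is the
connective cover of $L_\lambda\wedge A_1$. Put $Z=S_W\wedge A_1$. Lemma
\ref{lem:L}(3) and the same argument for $\tmf$ give equivalences
\[
R\wedge Z\simeq\tau_{\geq0}(L_W\wedge A_1)\simeq\tmf\wedge Z
\]
that are compatible with the unit maps from $Z$. In particular,
$\pi_0R/2=\F_2$, so there is a ring map $R\to H\F_2$.

We now have two maps from $R\wedge Z\simeq\tmf\wedge Z$ to $H\F_2\wedge Z$, and
they agree on $Z$. The cofiber of $Z\to\tmf\wedge Z$ is $7$-connected, while
the homotopy of $H\F_2\wedge Z$ vanishes above degree $6$. So the two maps are
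homotopic. Consequently $H_*R\otimes H_*Z\to A_*\otimes H_*Z$ is injective, with
image $H_*\tmf\otimes H_*Z$. It follows that $H_*R$ maps isomorphically to the
subcomodule $H_*\tmf$ of $A_*$, and $R$ is a realization.

The fiber of $R\to T$ is bounded above, so it is $K(1)$-acyclic and
$K(2)$-acyclic. This identifies the localizations of $R$. The composite
$R\to L_\lambda\to E$ is fixed by $F$ and $\lambda\varphi$, so it can be used in
Definition \ref{defn:lambda}.
\end{proof}

\section{The classification}\label{sctn:classify}

With the examples in hand, it remains to show that there are no others. We need
a gap in the homotopy of $R^+$ and a lifting property of the map
$M\to L'_\lambda$.

\begin{lemma}\label{lem:gap}
For any realization $R$, the map $\pi_nR\to\pi_nR^+$ is an isomorphism for
$n\geq-20$.
\end{lemma}

\begin{proof}
Let $I(X)$ be the fiber of $X\to X^+$. The homotopy of $I(\tmf)$ lies in degrees
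at most $-22$. By \eqref{eq:D}, the homotopy of $I(R)\wedge D$ lies in degrees
at most $-10$. The complex $D$ has nonzero rational homology, so it generates
the $2$-local sphere as a thick subcategory \cite{HSm}. Therefore $I(R)$ is
bounded above. If $\pi_nI(R)$ is its highest nonzero homotopy group, then the
top cell of $D$ makes $\pi_{n+12}(I(R)\wedge D)$ nonzero. Thus $n\leq-22$.
\end{proof}

\begin{lemma}\label{lem:lift}
Let $M'\to L'_\lambda$ be a map of $K(1)$-local $E_\infty$ rings that identifies
$\pi_0M'$ with $\cO=\cO_c$. Suppose that $\pi_{-1}M'=0$. Then the map
$M\to L'_\lambda$ of Section \ref{sctn:construct} lifts to an $E_\infty$ map
$M\to M'$.
\end{lemma}

\begin{proof}
Write $L'=L'_\lambda$, and choose a map $T_\zeta\to M'$. The two resulting maps
$T_\zeta\to L'$ differ by an element $x$ of $B$. Both take $f$ into $\cO$, so
$\psi(x)-x$ lies in $\cO$. By Lemma \ref{lem:AS}, so does $x$. After changing
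the map to $M'$ by $x$, we may assume that the two maps are homotopic.

The relation $r=\theta f-h(f)$ now holds in $\pi_0M'$, so we obtain a map
$M\to M'$. We must compare two points in the first term of the fiber sequence
\[
\Map_{E_\infty}(M,L')\to\Map_{E_\infty}(T_\zeta,L')
\xrightarrow{\ r\ }\Omega^\infty L' .
\]
They lie over the same component. Hence they differ by an element in the
cokernel of the map
\[
r_*:\pi_1L'\cong\pi_1\Map_{E_\infty}(T_\zeta,L')\to\pi_1L'=\eta B .
\]
We are free to change the nullhomotopy of $r$ in $M'$ by any element of
$\eta\cO$. So it suffices to show that $\eta\cO$ and the image of $r_*$ span
$\eta B$.

To compute $r_*$, use the $K(1)$-local $E_\infty$ ring $(L')^{S^1}$. Its $\pi_0$
is $B\oplus\epsilon B$, where $\epsilon$ corresponds to $\eta$ and
$2\epsilon=\epsilon^2=0$. The class $\theta\epsilon$ comes from
$\pi_1L_{K(1)}S$, which is generated by $\eta$ and $\eta^2\zeta$. Since $\zeta$
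vanishes in $L'$, we have $\theta\epsilon=\kappa\epsilon$ with $\kappa$ in
$\F_2$. Thus $\theta(\epsilon x)=\kappa\epsilon x^2$ and $\psi(\epsilon x)=0$
for $x$ in $B$. The loop $\eta x$ therefore takes $f$ to $f+\epsilon x$, and
\[
r_*(\eta x)=\eta\big(\kappa x^2+(f+h'(f))x\big).
\]
The coefficient $f+h'(f)$ is half the derivative of $\psi(f)$ with respect to
$f$. By the chain rule and Lemmas \ref{lem:f} and \ref{lem:critical}, it is
congruent to $y$ modulo $2$. The additive map $x\mapsto\kappa x^2+yx$ takes
$j^n$ to $j^{n-1}$ plus higher terms, so it maps $j^2\F_2[[j]]$ onto
$j\F_2[[j]]$. This group and $\cO/2$ span $B/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Proposition \ref{prop:exist} gives the realizations $R_{\lambda,c}$ and their
invariants. The rings $\cO_c$ are distinct, so part (2) follows.

Let $R$ be any realization. Choose $x$ and $\lambda$ as in Definition
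\ref{defn:lambda}. The space of $E_\infty$ maps $R\to E$ is discrete, so $x$
lifts to an $E_\infty$ map $R\to L_\lambda$. Proposition \ref{prop:points}
applies both to $R$ and to $R_{\lambda,0}$, whose $K(2)$-localization is
$L_\lambda$. We obtain an equivariant map $\cX(R_{\lambda,0})\to\cX(R)$ between
transitive $\bS$-sets with stabilizers of order $24$. It is a bijection, so
$K_*R\to K_*L_\lambda$ is an isomorphism. Hence $L_{K(2)}R\simeq L_\lambda$, and
\[
R^+=M'\times_{L'_\lambda}L_\lambda,\qquad\text{where }M'=L_{K(1)}R .
\]

By Lemma \ref{lem:gap}, $\pi_0R^+=\Z_2$ and $\pi_{-1}R^+=0$. The Mayer-Vietoris
sequence shows that $\pi_{-1}M'=0$ and that
\[
\Z_2\to\pi_0M'\oplus\pi_0L_\lambda\to B\to0
\]
is exact. By Lemma \ref{lem:L}(1), the ring $\pi_0M'$ maps isomorphically to a
complement. This complement is stable because $\theta$ is natural. By
Proposition \ref{prop:subrings}, it is $\cO_c$ for some $c$.

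Lemma \ref{lem:lift} now gives an $E_\infty$ map $T\to R^+$. On connective
covers, this is an $E_\infty$ map $R_{\lambda,c}\to R$ between realizations, so
it is an equivalence. This proves part (1). Part (3) follows because
$\lambda(\tmf)=1$ and $\cO(\tmf)=\Z_2\langle t\rangle=\cO_0$.
\end{proof}

\section{String orientations}\label{sctn:string}

In this section we prove Theorem \ref{thm:string}. We will show that an
orientation produces Hecke eigenforms of weights $4$ and $8$, and that these
force the critical point of $Q_c$ to be fixed. Throughout, $R=R_{\lambda,c}$,
and we suppose that there is an $E_\infty$ map $\mathit{MString}\to R$.

We use Rezk's logarithm \cite{Re}. It comes from a natural map
$\gl R\to L_{K(2)}R$ that is a $K(2)$-localization. For $E$ and $n>0$, it is
given on $\pi_{2n}$ by
\begin{equation}\label{eq:log}
\ell(z)=z-\tfrac12\sum_H\psi_H(z)+\tfrac12\psi_{[2]}(z).
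\end{equation}
Here $H$ runs over the three subgroups of order $2$ of the universal deformation
of our curve. The multiplicative operation $\psi_H$ evaluates a form on the
quotient by $H$ and pulls it back along the isogeny \cite{AHS}. It is
$\sigma$-semilinear. The operation $\psi_{[2]}$ corresponds to the full
$2$-torsion subgroup. It is $\sigma^2$-semilinear, and it multiplies a
$\varphi$-invariant form of weight $4$ by $16$. After $K(1)$-localization, the
operation for the canonical subgroup is $\psi$ \cite[Section 2.4]{LN}. In
particular, $\psi(c_4)=16w_0c_4$.

\begin{lemma}\label{lem:e}
There is a class $e$ in $\pi_8R$ such that $e\equiv v_1^4$ in $E_*/2$ and
$\ell(e)=\ell(e^2)=0$ in $E_*$. It generates $\pi_8M$ as an $\cO_c$-module.
\end{lemma}

\begin{proof}
Let $\str=\Sigma^{-1}ko\langle8\rangle$. The orientation extends the map
$\gl S\to\gl R$ over the cofiber $X$ of $J:\str\to\gl S$ \cite{AHR}. Since
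$\str$ is $K(2)$-acyclic, $L_{K(2)}X=L_{K(2)}S$. So the logarithm of any class
from $\pi_{8n}X$ comes from $\pi_{8n}L_{K(2)}S$. For $n>0$, its image in
$E_{8n}$ is zero, because that image is fixed by the center of $\bS$.

Let $n$ be $1$ or $2$. Let $\rho$ in $\pi_{8n-1}S$ be the image of a generator
of $\pi_{8n-1}\str$, and let $m$ be its order. Extend $\rho$ to a map
$S^{8n-1}\cup_me^{8n}\to\gl S$. The composite to $X$ factors through the top
cell. Let $e_n$ be the image in $\pi_{8n}R$ of the resulting class of
$\pi_{8n}X$. Then $\ell(e_n)=0$ in $E_*$.

By construction, the reduction of $e_n$ modulo $2$ comes from a class in
$\pi_{8n}(S/2)$ with Bockstein $(m/2)\rho$. This Bockstein has complex
$e$-invariant $1/2$, so the class is nonzero in $K$-theory
\cite[Section 12]{Ad}. Its $BP$-Hurewicz image is then the primitive
$v_1^{4n}$. Hence $e_n\equiv v_1^{4n}$ in $E_*/2$.

Put $e=e_1$. By \eqref{eq:D}, the homotopy groups of $R$ and $\tmf$ have the
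same ranks, so $\pi_{16}R$ has rank one. Thus $e^2$ is a rational multiple of
$e_2$, and $\ell(e^2)=0$ in $E_*$. Finally, the Adams self-map of $S/2$
identifies $\pi_8M/2$ with $(\cO_c/2)v_1^4$ inside $\pi_8L_{K(1)}E/2$. So $e$ is
a generator.
\end{proof}

The image of $e$ in $E_*$ is fixed by $\lambda\varphi$. Put $\mu=\lambda^{-4}$,
and choose a unit $a$ of $W$ such that $\sigma(a)=\mu a$. Then $e/a$ is fixed by
$\varphi$. In $\pi_8L'_W$, we can therefore write $e=agc_4$, where $g$ lies in
$B$ and $g\equiv1$ modulo $2$. Define
\begin{equation}\label{eq:x}
x=\frac{\psi(e)}{e}=16\mu w_0\frac{\psi(g)}{g},\qquad
\gamma=\frac{\psi_{[2]}(e)}{e}=16\mu^2 .
\end{equation}
The operation $\psi$ on $\pi_8$ is the one on $\pi_0$ of the ring $M^{S^8}$, so
it preserves $\pi_8M$. Hence $x$ lies in $\cO_c$. Since $x/16\equiv1$ modulo
$2$, it is a unit of $\cO_c$.

\begin{lemma}\label{lem:s}
The element $s=(x-\gamma)/2^8$ lies in $\cO_c$, and $\psi(s)$ is a unit multiple
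of $s^2$ in $\cO_c$. Moreover, $s$ is not constant modulo $2$.
\end{lemma}

\begin{proof}
Put $x_H=\psi_H(e)/e$. By \eqref{eq:log} and Lemma \ref{lem:e},
\[
\sum_Hx_H=2+\gamma,\qquad\sum_Hx_H^2=2+\gamma^2 .
\]
These are also the first two power sums of $1$, $1$, and $\gamma$. Hence the
$x_H$ are the roots of a polynomial $(X-1)^2(X-\gamma)-d$. One root is $x$, so
$d=(x-1)^2(x-\gamma)$.

Now pass to the quotient by the canonical subgroup. This replaces $d$ by
$\psi(d)$. The dual isogeny defines a subgroup of order $2$ of the quotient. The
two isogenies compose to multiplication by $2$, so the corresponding root is
$\gamma/x$. Therefore
\[
(\psi x-1)^2(\psi x-\gamma)=\psi(d)
=\Big(\frac\gamma x-1\Big)^2\Big(\frac\gamma x-\gamma\Big)
=\frac{\gamma(1-x)}{x^3}\,(x-\gamma)^2 .
\]
Both $x$ and $\gamma$ are $16$ times units, so $\psi(s)$ is a unit multiple of
$s^2$. Comparing powers of $2$ shows that $s$ is integral.

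Suppose that $s$ is constant modulo $2$. By \eqref{eq:x}, the element
$w_0\psi(g)/g$ is then constant modulo $32$. If $g$ is a constant multiple of
$1+2^iz$ with $i\geq1$, then
\begin{equation}\label{eq:g}
\psi(g)/g\equiv1+2^i(z^2-z)\pmod{2^{i+1}} .
\end{equation}
For $i\leq3$, it follows from \eqref{eq:psi} that $z^2-z$ is constant modulo
$2$. Then $z$ is constant modulo $2$, and we may increase $i$. For $i=4$, we
find that $t+z^2-z$ is constant modulo $2$. This is impossible, since $z^2-z$
cannot have a simple pole.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:string}]
By Theorem \ref{thm:main}, we may assume that $R=R_{\lambda,c}$. Regard $s$ as a
function of $y_c$ on the closed unit disc. By Lemma \ref{lem:s} and Weierstrass
preparation, it has a finite nonempty set of zeros. Let $m(z)$ be its order of
vanishing at $z$, and let $n(z)$ be the local degree of $Q_c$ at $z$. Lemma
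\ref{lem:s} gives
\[
m(Q_c(z))\,n(z)=2m(z).
\]
Choose $z$ with $m(z)$ maximal. Then $n(z)\geq2$. By Lemma \ref{lem:critical},
$z$ is the unique critical point and $n(z)=2$. So $m(Q_c(z))$ is also maximal,
and the same argument shows that $Q_c(z)$ is the critical point. Thus $z$ is
fixed. By Lemma \ref{lem:critical}, we conclude that $c=0$ and that $s$ vanishes
at $t=0$.

Now \eqref{eq:x} shows that $\psi(g)/g$ lies in $\cO_0$. We claim that $g$ does
too. Suppose that $g$ is a unit of $\cO_0$ times $1+2^iz$. As in \eqref{eq:g},
the element $z^2-z$ lies in $\cO_0/2$. By Lemma \ref{lem:AS}, so does $z$, and
we may increase $i$. This proves the claim.

Evaluate \eqref{eq:x} at the fixed point $t=0$, where $w_0=1$. We get
$x=16\mu$. Since $s$ vanishes there, we also get $x=\gamma=16\mu^2$. Therefore
$\lambda^4=1$, so $\lambda=\pm1$ and $R\simeq\tmf$.
\end{proof}

\section{Motivic modular forms}\label{sctn:mmf}

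In this last section, we return to the setting of \cite{I} and work with
$2$-complete cellular motivic spectra over $\C$. Let $H$ be the mod $2$ motivic
Eilenberg-Mac Lane spectrum, let $\M_2=\F_2[\tau]$, and let $A^\mot_*$ be the
dual motivic Steenrod algebra. The dual of motivic $A\mm A(2)$ is the comodule
\[
J_{*,*}=A^\mot_*\square_{A(2)^\mot_*}\M_2 .
\]
It is a free $\M_2$-module that is finite in each bidegree, and it is
concentrated in bidegrees $(s,w)$ with $s\geq2w$. The quotient
$A^\mot_*/J_{*,*}$ has no $\tau$-torsion. Setting $\tau=1$ recovers
$A_*\square_{A(2)_*}\F_2$.

\begin{defn}
A motivic spectrum $X$ is \emph{connective} if $\pi_{s,w}X=0$ whenever $s<0$ or
$s<w$. A \emph{motivic realization} is a connective, $2$-complete, cellular
$E_\infty$ ring $X$ such that $H_{*,*}X\cong J_{*,*}$ as comodules.
\end{defn}

We use the model of \cite{GIKR}. For a spectrum $X$, let $\Gamma X$ be the
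filtered spectrum with
\[
\Gamma_wX=\Tot\tau_{\geq2w}(X\wedge MU^{\wedge\bullet+1}).
\]
The functor $\Gamma$ is lax symmetric monoidal. Our motivic category is the
category of $2$-complete $\Gamma S$-modules, with $\pi_{s,w}X=\pi_sX_w$; see
\cite{Ps} and \cite[Appendix C]{BHS} for the monoidal comparison. Betti
realization is the completed colimit over $w$, and it takes $\Gamma X$ to $X$
when $X$ is $2$-complete and bounded below.

We need three facts from \cite{GIKR}. First, $\Gamma H\F_2=H$ and
$\Gamma MU=MGL$. Second, if $X$ is bounded below and $X'$ is a bounded below
complex of finite type with even cells, then
$\Gamma X\wedge\Gamma X'\simeq\Gamma(X\wedge X')$, and each $2i$-cell of $X'$
gives a $(2i,i)$-cell of $\Gamma X'$. Third, $\mmf=\Gamma\tmf$ has homology
$J_{*,*}$. We also use that $H=MGL/(2,x_1,x_2,\ldots)$, where $x_i$ has bidegree
$(2i,i)$.

\begin{lemma}\label{lem:nakayama}
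Let $X$ be connective and $2$-complete.
\begin{enumerate}
\item If $H_{*,*}X=0$, then $X=0$.
\item If $H_{s,w}X=0$ for $s<2w$, then the same holds for the homotopy of the
$2$-completion of $MGL^{\wedge n}\wedge X$, for all $n\geq1$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $X\neq0$, choose a nonzero class in $\pi_{s,w}(X/2)$ with $s-w$ minimal, and
then with $s$ minimal. The spectrum $H\wedge X$ is built from $X/2$ by attaching
copies of $\Sigma^{2a+b,a}X/2$ with $a\geq1$ and $b\geq0$. By minimality, none
of them can kill our class. This proves (1).

For (2), put $X_i=(MGL\wedge X)/(2,x_1,\ldots,x_i)$ for $i\geq0$. Suppose that
some $\pi_{s,w}X_i$ with $s<2w$ is nonzero, and choose one with $s-w$ minimal.
Multiplication by each $x_n$ preserves $s-2w$ and increases $s-w$. So this group
injects into $\pi_{s,w}X_n$ for all $n\geq i$, and hence into $H_{s,w}X$. This
is a contradiction, so the homotopy of $X_0$ vanishes for $s<2w$. The result
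follows because $MGL^{\wedge n}$ is a sum of copies of $\Sigma^{2a,a}MGL$.
\end{proof}

\begin{thm}\label{thm:motivic}
Every motivic realization is equivalent, as an $E_\infty$ ring, to exactly one
of the motivic realizations $\Gamma R_{\lambda,c}$. It is equivalent to
$\mmf=\Gamma R_{1,0}$ if and only if its Betti realization has an $E_\infty$
string orientation.
\end{thm}

\begin{proof}
Let $R$ be a realization. The $n$th normalized term in the definition of
$\Gamma_wR$ is $\max(2w,2n)$-connective, so $\Gamma R$ is connective. By
\eqref{eq:D}, we have $\Gamma R\wedge\Gamma D\simeq\mmf\wedge\Gamma D$. Hence
$H_{*,*}\Gamma R$ is a free $\M_2$-module with the same bigraded dimensions as
$J_{*,*}$. Its map to $A^\mot_*$ becomes the classical inclusion when $\tau=1$.
So this map is injective and lands in $J_{*,*}$. By counting dimensions, its
image is $J_{*,*}$. Thus $\Gamma R$ is a motivic realization.

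Conversely, let $X$ be a motivic realization. Its Betti realization $R$ is
connective and has the homology of $\tmf$, so $R$ is a realization. Consider the
canonical map from $X\wedge MGL^{\wedge\bullet+1}$ to the constant filtered
object $R\wedge MU^{\wedge\bullet+1}$, with both sides $2$-completed. By Lemma
\ref{lem:nakayama}(2), it factors through the cover
$w\mapsto\tau_{\geq2w}(R\wedge MU^{\wedge\bullet+1})$. The factorization is a
map of $E_\infty$ algebras over $MGL^{\wedge\bullet+1}$, because this cover is
the connective cover for a multiplicative $t$-structure
\cite[Section 2]{GIKR}.

Totalizing gives an $E_\infty$ map $X\to\Gamma R$ whose Betti realization is the
identity. The homology of each side is isomorphic to $J_{*,*}$, and the induced
map is an isomorphism after inverting $\tau$. It is therefore injective, and
hence bijective. Lemma \ref{lem:nakayama}(1), applied to the cofiber, shows that
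$X\simeq\Gamma R$.

So $\Gamma$ and Betti realization are inverse bijections on equivalence classes.
Theorems \ref{thm:main} and \ref{thm:string}, together with the orientation of
\cite{AHR}, finish the proof.
\end{proof}

\end{document}
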